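\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\defemph}[1]{\textbf{#1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\sE}{\mathrm{s}\mathcal{E}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PA}{\mathrm{PAsm}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Set}{\mathrm{Set}}
\newcommand{\Eff}{\mathrm{Eff}}
\newcommand{\RT}{\mathrm{RT}}
\newcommand{\Ex}{\mathrm{Ex}^{\infty}}
\newcommand{\Eq}{\mathrm{Eq}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Hom}{\mathrm{Hom}}
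\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\trip}{\mathsf{P}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\tV}{\widetilde{V}}

\title{Elementary $\infty$-toposes from realizability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assuming a proper class of inaccessible cardinals, we show that every topos arising from a tripos on $\Set$ is the category of $0$-truncated objects of an elementary $\infty$-topos, with finite colimits, a subobject classifier, and univalent universes of untruncated objects. In particular, there is an effective $\infty$-topos.

It follows that each such topos extends to a model of homotopy type theory with the same higher-order arithmetic. The effective model satisfies Church's thesis, countable choice and Whitehead's principle, and has a univalent impredicative universe containing all propositions.
\end{abstract}

\maketitle

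\section{Introduction}

Elementary toposes are the models of intuitionistic higher-order logic, and they come from two main sources. Sheaf toposes come from geometry. Realizability toposes, beginning with Hyland's effective topos $\Eff$ \cite{Hyl}, come from computation. It is largely because of this second family that elementary topos theory is more than an axiomatization of Grothendieck's.

Kapulkin and Lumsdaine \cite{KL} proposed that homotopy type theory should be related in the same way to \emph{elementary $\infty$-toposes}, through a functor $\Cl_\infty$ from type theories to $\infty$-categories. Their conjectures have since been established for finite limits \cite{KS,NU}, for dependent products \cite{Che}, and very recently for univalent universes \cite{Mar,Pet}. A model of homotopy type theory can therefore now be given by purely $\infty$-categorical means.

This leaves the question of which elementary $\infty$-toposes there are. Sheaf toposes have higher analogues \cite{Lur,Shu19}, and so do their filter quotients \cite{Ras21}. For realizability the question has been open for many years. Its basic case asks for an elementary $\infty$-topos whose $0$-truncated objects form $\Eff$.

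Our first result is the construction of such an $\infty$-topos, for the realizability topos of any partial combinatory algebra. It satisfies the full list of axioms proposed by Shulman \cite{Shu17}; in particular it has pushouts, and hence all the spheres. It also has a univalent universe which contains every proposition and is closed under products indexed by \emph{arbitrary} objects.

Our second result extends the existence theorem to the topos of any tripos on $\Set$. This includes modified, relative, extensional and Lifschitz realizability, as well as Krivine's classical realizability. Both results are stated in Theorem~\ref{thm:main}. As a consequence, any independence result for higher-order arithmetic obtained from a tripos holds also for homotopy type theory with pushouts and propositional resizing (Corollary~\ref{cor:models}).

The construction is as follows. We take simplicial sets \emph{internal} to a realizability topos, so that everything is realized uniformly in the dimension, and invert the maps which are weak equivalences according to the internal logic. Projective resolutions give a model structure and dependent products. The universes are classifying spaces of categories of weak equivalences. A general tripos is then reached by passing to sheaves.

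One tool may be useful elsewhere. It is a transfer principle (Proposition~\ref{prop:transfer}), by which every computably presented geometric theorem of classical mathematics holds in every realizability topos. It lets us use classical simplicial homotopy theory without redeveloping it constructively.

There is much earlier work on this problem. Stekelenburg \cite{Ste} studied Kan complexes in realizability categories. Uemura \cite{Uem} constructed a univalent impredicative universe in cubical assemblies, and showed that it fails propositional resizing. Swan and Uemura \cite{SU} showed that Church's thesis fails in that model, but holds in a reflective subuniverse. Van den Berg \cite{vdB} presented $\Eff$ by a path category, and obtained univalence and resizing together at low truncation levels. Awodey and Emmenegger \cite{AE} proposed an effective $2$-topos, and an extension to higher truncation levels has been announced by Anel, Awodey and Barton. Maruyama has considered higher triposes in which, by the account in \cite[\S 3]{Pet}, each universe classifies maps of bounded truncation level. To our knowledge, no previous construction has $\Eff$ as its sets together with pushouts and universes of untruncated types. Our model structure is an internal form of Quillen's \cite[II.4]{Qui}, and is closely related to the constructive ones of \cite{GH,GHSS}. Other borrowed ideas are credited where they are used.

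We work in ZFC with a proper class of inaccessible cardinals. Only the two final corollaries depend on the internal language theorem, which we take from the preprint \cite{Pet}.

\section{Background}

This section fixes terminology and states the results on $\infty$-categories and on realizability that we use without proof.

\subsection{Elementary \texorpdfstring{$\infty$}{infinity}-toposes}

We use type-theoretic notation for constructions in locally cartesian closed $\infty$-categories. For a map $u : \tU \to U$, write $\Eq(u) \to U \times U$ for the object of equivalences $\tU_a \simeq \tU_b$. It is a subobject of the fibrewise exponential.

\begin{definition}
The map $u$ is \defemph{univalent} if the canonical map $U \to \Eq(u)$ is an equivalence. A map is \defemph{classified} by $u$ if it is a pullback of $u$. A \defemph{universe} is a univalent map such that the classified maps include the equivalences and are closed under composition, diagonals, dependent products along classified maps, and finite colimits in each slice.
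\end{definition}

\begin{definition}[cf.\ \cite{Shu17,Ras18}] \label{def:eltop}
An \defemph{elementary $\infty$-topos} is a locally cartesian closed $\infty$-category with finite limits, finite colimits and a subobject classifier, in which every map is classified by some universe.
\end{definition}

This is stronger than the notion in \cite{Pet}, which asks for neither colimits nor a subobject classifier.

\begin{fact}[{\cite[\S 3]{GK}}] \label{fact:univalent}
If $u$ is univalent and $f : Y \to X$ is any map, then $\sum_{x : X} \sum_{a : U} (Y_x \simeq \tU_a) \to X$ is a monomorphism. It is an equivalence exactly when $f$ is classified by $u$.
\end{fact}

We will need the following part of the internal language theorem.

\begin{theorem}[{\cite[Thm.~5.30]{Pet}}] \label{thm:language}
Let $\mathcal{C}$ be a small, finitely complete, locally cartesian closed $\infty$-category with univalent maps $u_n : \tU_n \to U_n$ for $n \in \N$. Suppose that the maps classified by $u_n$ include the equivalences and are closed under composition, diagonals and dependent products; that $u_{n+1}$ classifies $u_n$ and $U_n \to 1$; and that every map is classified by some $u_n$.

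Then, given the supply of inaccessible cardinals assumed in \cite{Pet}, there is a contextual category $\mathbf{C}$ with $\Sigma$-, $\Pi$- and identity types, function extensionality and a cumulative hierarchy of univalent universes, and an equivalence $\Cl_\infty \mathbf{C} \simeq \mathcal{C}$ taking its $n$th universe to $u_n$.
\end{theorem}

Model categories are meant in Quillen's original sense: only finite limits and colimits are required, and factorizations need not be functorial.

\begin{fact}[{\cite[\S\S 7.5--7.6]{Cis}, \cite{MG}}] \label{fact:model}
The $\infty$-categorical localization $\mathcal{M}_\infty$ of a model category $\mathcal{M}$ has finite limits and colimits, computed by homotopy pullbacks and pushouts. For $B$ fibrant, $(\mathcal{M}/B)_\infty \simeq \mathcal{M}_\infty/B$. A square in $\mathcal{M}_\infty$ from a cofibration between cofibrant objects to a map between fibrant objects is represented by a commutative square in $\mathcal{M}$. A Quillen adjunction induces an adjunction between localizations.
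\end{fact}

\subsection{Triposes and realizability toposes}

For triposes we refer to \cite{HJP,vO}. All our triposes are based on $\Set$, and $\Set[\trip]$ denotes the topos of a tripos $\trip$.

\begin{definition}[\cite{Hof}]
A \defemph{filtered ordered partial combinatory algebra}, or briefly an \defemph{algebra}, is a poset $A$ with a partial application and an upward closed subset $\Phi$, such that:
\begin{enumerate}
\item if $ab$ is defined, $a' \le a$ and $b' \le b$, then $a'b'$ is defined and $a'b' \le ab$;
\item $\Phi$ is closed under application;
\item there are $\mathsf{k}, \mathsf{s} \in \Phi$ such that $\mathsf{k}ab \le a$, $\mathsf{s}ab$ is defined, and $\mathsf{s}abc \le ac(bc)$ whenever the right side is defined.
\end{enumerate}
Let $DA$ be the set of downward closed subsets of $A$. The \defemph{realizability topos} $\RT(A,\Phi)$ is the topos of the tripos $X \mapsto (DA)^X$, in which $\alpha \vdash \beta$ when some $e \in \Phi$ satisfies $ea \in \beta(x)$ for all $x$ and all $a \in \alpha(x)$.
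\end{definition}

An ordinary partial combinatory algebra is the case where the order is discrete and $\Phi = A$. We then write $\RT(A)$. Kleene's first algebra gives $\Eff$. In any algebra, $\Phi$ contains pairing and fixed point combinators, numerals $\overline{n}$, and codes for the primitive recursive functions.

\begin{definition}
A \defemph{partitioned assembly} is a set $X$ with a labelling $\ell : X \to A$. A morphism is a function $f$ for which some $e \in \Phi$ satisfies $e\,\ell(x) \le \ell(fx)$ for all $x$. These form a category $\PA$. We write $\nabla X$ for the set $X$ with constant label $\mathsf{k}$; every function into $\nabla X$ is a morphism.
\end{definition}

\begin{fact}[\cite{RR} for $\Eff$; see \cite{Zoe} in general] \label{fact:pasm}
$\PA$ is a full subcategory of $\RT(A,\Phi)$, closed under finite limits and finite sums, which are computed on underlying sets. Its objects are projective, and every object of $\RT(A,\Phi)$ is a quotient of one of them. The natural numbers object is $\N$ with labels $\overline{n}$.
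\end{fact}

\section{Admissible toposes}

Here we isolate the properties of realizability toposes on which the construction rests, and derive the transfer principle from one of them.

Let $\E$ be an elementary topos with a natural numbers object $\N$. To argue \emph{internally} is to argue in the internal logic of $\E$, possibly with parameters. Objects are then called sets, and ``there is'' means the existential quantifier of that logic.

\subsection{Free sets and small sets}

The following is a variant of the notions of smallness in \cite{JM,Str}, adapted to the presence of projectives.

\begin{definition} \label{def:base}
Let $\tV \to V$ be a map in $\E$. Internally, call a set \defemph{free} if it is isomorphic to some fibre $\tV_v$, and \defemph{small} if it is a quotient of a free set. The map is a \defemph{base} if internally:
\begin{enumerate}
\item[(B1)] a product of inhabited sets indexed by a free set is inhabited;
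\item[(B2)] $0$, $1$, $2$ and $\N$ are free; a sum of free sets indexed by a free set is free; and $\{ * \mid x = y \}$ is free whenever $x,y$ are elements of a free set;
\item[(B3)] subsets of small sets are small, and $Y^X$ is small when $X$ and $Y$ are.
\end{enumerate}
\end{definition}

\begin{lemma} \label{lem:small}
For any base, the following hold internally.
\begin{enumerate}
\item Free sets are closed under finite limits, finite sums and decidable subsets.
\item Small sets are closed under quotients, and under sums and products with small index set. If a set is small on the assumption that it is inhabited, then it is small.
\item If $S$ is small and each $s \in S$ is related to some element of a set $T$, then there is a small subset $T' \subseteq T$ such that each $s \in S$ is related to an element of $T'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The constructions in (1) are iterated sums of the sets in (B2). For (3), cover $S$ by a free set $F$, choose a map $F \to T$ by (B1), and take its image.

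For a sum $\sum_{s \in S} Y_s$ in (2), take a free cover $c : F \to S$ and choose for each $f \in F$ a surjection $\tV_{v(f)} \to Y_{c(f)}$. The sum is then covered by the free set $\sum_f \tV_{v(f)}$. The product is a subset of $(\sum_s Y_s)^S$. Finally, any set $Y$ is the sum of copies of itself indexed by the small set $\{ * \mid Y \text{ is inhabited} \}$.
\end{proof}

\begin{definition} \label{def:admissible}
The topos $\E$ is \defemph{admissible} if:
\begin{enumerate}
\item[(A1)] its terminal object is projective;
\item[(A2)] whenever $T \subseteq \N^{<\omega}$ is a primitive recursive tree with no infinite branch in $\Set$, induction over $T$ holds internally: a subset of $T$ that contains each node all of whose children it contains is the whole of $T$;
\item[(A3)] it comes with a well-ordered class of bases, called \defemph{levels}, such that a set free at one level is free at all later ones, $\Omega$ is small at the lowest level, and every object is small at some level.
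\end{enumerate}
\end{definition}

By (A1), an object that is internally inhabited has a global element. So an internal existence statement without parameters has an actual witness, and in particular free objects are projective. We use this constantly.

\begin{lemma} \label{lem:dc}
Dependent choice holds internally in an admissible topos.
\end{lemma}

\begin{proof}
Given a total relation on a set, cover the set by a free set $F$ and pull the relation back. By (B1) it contains the graph of a function $F \to F$. Iterate this function from a preimage of the starting point.
\end{proof}

\subsection{The transfer principle}

Fix a relational signature whose symbols and arities are enumerated primitive recursively. A \defemph{geometric sequent} has the form
\[ \varphi(\vec x) \ \vdash\ \textstyle\bigvee_{k} \exists \vec y_k\, \psi_k(\vec x, \vec y_k), \]
where $\varphi$ and the $\psi_k$ are finite conjunctions of atomic formulas and the disjunction is countable, possibly empty. A sequence $(\sigma_n)_{n \in \N}$ of sequents is \defemph{effective} if the antecedent of $\sigma_n$ and its $k$th disjunct (or the information that this entry is blank) are primitive recursive in $n$ and $k$.

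An internal structure is a set $M$ with a subset of $\N \times \mathrm{List}(M)$ interpreting the symbols. That $M$ satisfies an effective sequence is a single internal formula, in which $n$ and $k$ range over the natural numbers object. In a realizability topos, it asks for one realizer that works for all $n$.

\begin{proposition} \label{prop:transfer}
Let $(\tau_m)$ and $(\sigma_n)$ be effective sequences, such that every structure in $\Set$ satisfying all $\tau_m$ satisfies all $\sigma_n$. If $\E$ satisfies \textup{(A2)}, the same implication holds internally in $\E$.
\end{proposition}

\begin{proof}
We use the usual proof-search tree for geometric logic, as in \cite{CLR}. Treat equality as one more relation symbol, and add the congruence axioms to the $\tau_m$. Fix a primitive recursive list of all pairs $(m, \vec c\,)$, with $\vec c$ a tuple of numbers, in which every pair occurs infinitely often.

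Each node of the tree other than the root carries a number $n$, a finite set $F$ of atomic facts about finitely many numbers, and a distinguished tuple $\vec x$. The $n$th child of the root carries the antecedent of $\sigma_n$. The number $n$ and the tuple $\vec x$ are inherited by descendants. Consider a node $(n,F,\vec x)$ at depth $d$.
\begin{enumerate}
\item If one of the first $d$ disjuncts of $\sigma_n$ holds of $\vec x$ in $F$, the node is a leaf.
\item Otherwise, let $(m,\vec c\,)$ be the $d$th pair in the list. If $\vec c$ lies in $F$ and satisfies the antecedent of $\tau_m$, the node has one child for each disjunct $\exists \vec y\, \psi_k$ of $\tau_m$. This child adds to $F$ fresh elements $\vec y$ and the facts $\psi_k(\vec c, \vec y)$.
\item In the remaining case the node has one child, which again carries $F$.
\end{enumerate}
This tree is primitive recursive. The union of the sets $F$ along an infinite branch, divided by its equality relation, would satisfy all $\tau_m$ and refute $\sigma_n$ at $\vec x$. So there is no infinite branch.

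Now argue internally, with $M$ satisfying all $\tau_m$. We claim that for every node $(n,F,\vec x)$ and every homomorphism $h : F \to M$, the tuple $h\vec x$ satisfies the conclusion of $\sigma_n$. By (A2), we may assume this for the children of the node. In cases (1) and (3) the claim is immediate. In case (2), $M$ satisfies $\tau_m$, so $h$ extends to some child, and the claim follows. At the children of the root, the claim says that $M$ satisfies all $\sigma_n$.
\end{proof}

\subsection{Realizability toposes are admissible}

\begin{proposition} \label{prop:rt-admissible}
For every algebra $(A,\Phi)$, the topos $\RT(A,\Phi)$ is admissible, with one level for each inaccessible cardinal $\kappa > |A|$.
\end{proposition}

\begin{proof}
Fact~\ref{fact:pasm} gives (A1). It also shows that internal statements may be checked with parameters ranging over a partitioned assembly $Z$.

For (A2), let $S(z,t) \in DA$ be a predicate on $Z \times T$ for which the induction step is valid. Since $T$ and its child relation are decidable, this gives $h \in \Phi$ with the following property: if $r\,\overline{t'} \in S(z,t')$ for all children $t'$ of $t$, then $h\, \ell(z)\, \overline{t}\, r \in S(z,t)$. By the recursion theorem there is $e \in \Phi$ such that $ea$ is always defined, and $e\,a\,b \le h\,a\,b\,(ea)$ whenever the right side is defined. Induction over $T$ in $\Set$ shows that $e\,\ell(z)\,\overline{t} \in S(z,t)$ for all $z$ and $t$.

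For (A3), fix $\kappa$. Let $V$ be $\nabla$ of the set of pairs $(\lambda, \ell)$, with $\lambda < \kappa$ an ordinal and $\ell : \lambda \to A$. Let $\tV$ consist of the triples $(\lambda,\ell,i)$ with $i \in \lambda$, labelled by $\ell(i)$. Up to isomorphism, the pullbacks of $\tV \to V$ to $Z \in \PA$ are exactly the maps $X \to Z$ in $\PA$ with fibres of cardinality less than $\kappa$. Indeed, such a map is classified by sending $z$ to an enumeration of its labelled fibre; the pullback labels $x$ by the pair of $\ell(x)$ and the label of its image, and the latter can be computed from $\ell(x)$. Since $Z$ is projective, these maps are also exactly the families of free sets over $Z$.

Now (B1) holds because such an $X$ is projective, and (B2) because such maps are closed under composition and diagonals.

A subobject of $X \in \PA$ is given by some $\alpha : X \to DA$. It is covered by $\{ (x,a) \mid a \in \alpha(x) \}$, labelled by the pair of $\ell(x)$ and $a$, and this has fibres of size at most $|A|$ over $X$. So subsets of free sets are small, and hence so are subsets of small sets.

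If $X' \to X$ and $Y' \to Y$ are free covers, then $Y^X$ is a subset of $Y^{X'}$, which by (B1) is a quotient of $Y'^{X'}$. So for (B3) it remains to consider families $X, Y$ of free sets over $Z$. Cover their exponential over $Z$ by some $G \in \PA$. Each $g \in G$ has an image $z \in Z$ and a label, and determines a function $X_z \to Y_z$. Choose one representative for each triple of such data that occurs, giving $G' \subseteq G$. The retraction $G \to G'$ preserves labels, so is a morphism, and it commutes with evaluation. Hence $G'$ still covers the exponential. Its fibres over $Z$ have size less than $\kappa$, since $\kappa$ is inaccessible.

Finally, $\Omega$ is covered by $\nabla DA$, and every object is covered by a partitioned assembly, whose cardinality is below some inaccessible.
\end{proof}

\section{Equivalences, fibrations, and cofibrations of internal simplicial sets}

From here until the end of Section~\ref{sec:sheaves}, $\E$ is an admissible topos. In this section we put a model structure on its internal simplicial sets. We then check that the resulting $\infty$-category satisfies all the axioms of Definition~\ref{def:eltop} other than the existence of universes.

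\subsection{Equivalences and fibrations}

Let $\sE$ be the category of internal presheaves on the simplex category built from the natural numbers object of $\E$. We regard objects of $\E$ as discrete objects of $\sE$.

\begin{definition}
A map in $\sE$ is a \defemph{fibration} if, internally, every lifting problem against a horn inclusion has a solution. It is a \defemph{trivial fibration} if the same holds for boundary inclusions. An object $X$ is \defemph{Kan} if $X \to 1$ is a fibration. Its \defemph{homotopy sets} are then $\pi_0 X$ and the groups $\pi_k(X,x)$, defined combinatorially.

Put $(\Ex X)_k = \operatorname{colim}_m \Hom(\mathrm{sd}^m \Delta^k, X)$, formed internally. A map $f$ is a \defemph{weak equivalence} if, internally, $\Ex f$ is bijective on $\pi_0$ and on all $\pi_k$ at all vertices.
\end{definition}

These are the definitions of local homotopy theory \cite{Jar}, with the dimension made an internal variable. That change is essential. Since $\Eff$ lacks countable sums, $\Ex$ cannot be formed for externally indexed simplicial objects.

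\begin{lemma} \label{lem:classical}
The following hold internally.
\begin{enumerate}
\item $\Ex X$ is Kan, and $X \to \Ex X$ is a weak equivalence, bijective on vertices. Weak equivalences satisfy 2-out-of-3, are closed under retracts and simplicial homotopy, and include the simplicial homotopy equivalences. Between Kan complexes, they are the maps bijective on homotopy sets. The trivial fibrations are the fibrations that are weak equivalences. A fibration of Kan complexes has a long exact sequence.
\item Every map $X \to Y$ factors as a weak equivalence followed by a fibration, through $\Ex X \times_{\Ex Y} (\Ex Y)^{\Delta^1} \times_{\Ex Y} Y$.
\item Weak equivalences are stable under pullback along fibrations. The pushout product of a monomorphism with a horn inclusion is a weak equivalence.
\item A weak equivalence between fibrations over $B$ is a weak equivalence on the fibre over each vertex. Conversely, a map of fibrations over $B$ is a weak equivalence if it is one on the fibres over a set of vertices meeting every component of $B$.
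\item If $Y \to X$ is a fibration whose diagonal $Y \to Y \times_X Y$ is a weak equivalence, then $Y$ maps by a weak equivalence to the union of the components of $X$ that it meets. If $X$ is Kan and the diagonal of $X^{\Delta^1} \to X \times X$ is a weak equivalence, then so is $X \to \pi_0 X$.
\end{enumerate}
\end{lemma}

\begin{proof}
All of this is true in $\Set$ \cite{GJ}. By Proposition~\ref{prop:transfer}, it suffices to express the hypotheses and conclusions by effective sequences of sequents.

A finite diagram of simplicial sets is a structure with a predicate for each set of simplices and a relation for the graph of each map and operator. The laws it must satisfy form an effective sequence, as do the conditions of being a monomorphism, a fibration or a trivial fibration.

Each auxiliary object in the statement is built from the given ones by finite limits and countable colimits, of primitive recursively given shapes. Thus its elements are represented by a natural number together with a finite tuple of given simplices, subject to finitely many equations determined by the number. Equality of two represented elements is a countable disjunction of existentially quantified conditions of the same kind. This applies in particular to $\Ex X$ and its homotopy sets. Surjectivity or injectivity of a map between such objects is therefore an effective sequence, with one sequent for each shape of representative or pair of representatives. Hence so are the assertions that a map is a weak equivalence and that a sequence is exact.
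\end{proof}

\subsection{Cell inclusions and the model structure}

In the next definition and two lemmas we fix a base and argue internally. A simplicial set is small if all its sets of simplices are.

\begin{definition}
A \defemph{cell inclusion} $A \to X$ is the union of a chain $A = X^{(-1)} \subseteq X^{(0)} \subseteq \cdots$, in which $X^{(k)}$ is obtained from $X^{(k-1)}$ by attaching a free set of $k$-simplices along their boundaries. We call $X$ \defemph{cellular} if $\emptyset \to X$ is a cell inclusion.
\end{definition}

\begin{lemma} \label{lem:cellular}
A simplicial set is cellular if and only if its sets of simplices are free and the image of each degeneracy map $s_i$ is decidable. In that case, the inclusion of any degreewise decidable simplicial subset is a cell inclusion. Cellular simplicial sets are closed under finite limits, and a cell inclusion with cellular domain has cellular codomain.
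\end{lemma}

\begin{proof}
If $A \to X$ is a cell inclusion with cells $N_m$, then $X_k$ is the sum of $A_k$ and of one copy of $N_m$ for each surjection $\sigma : [k] \to [m]$. An element of that copy is in the image of $s_i$ exactly when $\sigma(i) = \sigma(i+1)$. This proves necessity, and also the last assertion once sufficiency is known.

Conversely, when degeneracy is decidable, the usual proof of the Eilenberg--Zilber lemma is constructive, as exploited in \cite{GH}. It presents $X$ as obtained from a decidable $A$ by attaching the nondegenerate simplices outside $A$. These form decidable subsets of free sets, so are free.

For finite limits, use Lemma~\ref{lem:small}(1), and note that $x$ is in the image of $s_i$ if and only if $s_i d_i x = x$. In a limit this equation is checked componentwise.
\end{proof}

\begin{lemma} \label{lem:lifting} \leavevmode
\begin{enumerate}
\item Every lifting problem of a cell inclusion against a trivial fibration has a solution.
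\item So does every lifting problem of a cell inclusion against a fibration, if the cell inclusion is a weak equivalence.
\item Every map of small simplicial sets has a factorization as a cell inclusion followed by a trivial fibration.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (B1), a solution on $X^{(k-1)}$ extends to $X^{(k)}$. Apply dependent choice.

(2) Let $A \to X$ be the inclusion. By pulling back, we may assume that the fibration is $Y \to X$ and that we are extending a partial section $A \to Y$. Factor this as a weak equivalence $A \to Y'$ followed by a fibration $Y' \to Y$. Then $Y' \to X$ is a fibration and a weak equivalence, so (1) applies.

(3) Let $A \to Y$ be the map, and suppose $X^{(k-1)} \to Y$ has been constructed. The set of squares from $\partial\Delta^k \to \Delta^k$ to this map is small. Cover it by some $\tV_v$, and attach one $k$-simplex for each element of $\tV_v$. A finite run of this process is described by a list of elements of $V$ and some maps on the corresponding fibres, so the finite runs form a set. Dependent choice gives an infinite run, with union $X$. Any map $\partial\Delta^k \to X$ lands in $X^{(k-1)}$, so $X \to Y$ is a trivial fibration.
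\end{proof}

When no base is specified, ``free'' and ``cellular'' will mean free and cellular at some level. A \defemph{cofibration} is a map with the left lifting property, in the category $\sE$, against all trivial fibrations.

\begin{proposition} \label{prop:model}
These classes form a right proper model structure on $\sE$. Cell inclusions are cofibrations, and every map is weakly equivalent to a fibration between cellular Kan objects.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:lifting} and (A1), cell inclusions are cofibrations, and every map factors as a cell inclusion followed by a trivial fibration. For the other factorization, apply Lemma~\ref{lem:classical}(2) and then factor the weak equivalence in this way. Trivial cofibrations lift against fibrations by the proof of Lemma~\ref{lem:lifting}(2). The remaining axioms and right properness are in Lemma~\ref{lem:classical}. The last assertion follows from Lemma~\ref{lem:cellular}, since both factorizations begin with a cell inclusion.
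\end{proof}

\begin{definition}
$\Sp(\E)$ is the $\infty$-categorical localization of $\sE$ at the weak equivalences.
\end{definition}

By Fact~\ref{fact:model}, it has finite limits and colimits.

\subsection{Logical structure}

\begin{lemma} \label{lem:pi}
Let $p : X \to B$ be a fibration between Kan objects. Suppose that, internally, the pullback $p^*\Delta^k$ along every simplex of $B$ is cellular, at some fixed level. Then pullback along $p$ in $\Sp(\E)$ has a right adjoint, which is computed on fibrations by the dependent product $\Pi_p$ of the topos $\sE$.
\end{lemma}

\begin{proof}
Let $q$ be a trivial fibration over $X$. Internally, a lifting problem of $\partial\Delta^k \to \Delta^k$ against $\Pi_p q$ transposes to one of $p^*\partial\Delta^k \to p^*\Delta^k$ against $q$. This inclusion is degreewise decidable, hence a cell inclusion, so there is a solution. Thus $\Pi_p$ preserves trivial fibrations, and $p^*$ preserves cofibrations. By right properness, $p^*$ also preserves weak equivalences and computes pullback in $\Sp(\E)$. So $p^* \dashv \Pi_p$ is a Quillen adjunction, and Fact~\ref{fact:model} applies.
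\end{proof}

The hypothesis holds when $X$ and $B$ are cellular, by Lemma~\ref{lem:cellular}. It also holds for a family of cellular Kan complexes over any discrete object, and for the pullbacks of such a family. The first case gives:

\begin{corollary} \label{cor:lcc}
$\Sp(\E)$ is locally cartesian closed. \qed
\end{corollary}

Call a map of $\Sp(\E)$ a \defemph{cover} if it induces an epimorphism on $\pi_0$.

\begin{proposition} \label{prop:sets} \leavevmode
\begin{enumerate}
\item The functor $\E \to \Sp(\E)$ is an equivalence onto the $0$-truncated objects, with left adjoint $\pi_0$.
\item The object $\Omega$ of $\E$ is a subobject classifier of $\Sp(\E)$.
\item Every object is covered by a free object of $\E$, and pullback along a cover reflects equivalences.
\item $\N$ is a natural numbers object of $\Sp(\E)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The functor $\pi_0 : \sE \to \E$ inverts weak equivalences, so its adjunction with the inclusion descends to the localization. The counit is still invertible, so $\E \to \Sp(\E)$ is fully faithful. Its values are $0$-truncated, and it reaches all $0$-truncated objects by Lemma~\ref{lem:classical}(5).

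(2) By the same lemma, pullback identifies subobjects of $\pi_0 X$ in $\E$ with subobjects of $X$ in $\Sp(\E)$. By (1), $\Map(X,\Omega) \simeq \Hom(\pi_0 X, \Omega)$.

(3) Take a free cover of the object of vertices. The second assertion is Lemma~\ref{lem:classical}(4).

(4) Consider the $\infty$-category of objects equipped with a point and an endomorphism. It has finite limits, so $\N$ is initial provided every map $Y \to \N$ in it has a section. Take $Y$ cellular and Kan, so that its structure and the map to $\N$ are given by maps of $\sE$. These commute strictly, since $\N$ is discrete. Recursion in $\sE$ gives a structure-preserving map $\N \to Y$, and uniqueness of recursion in $\E$ shows that it is a section.
\end{proof}

\section{The universe construction} \label{sec:universes}

Fix a base whose free sets are free at some level. This may be a level itself, but we will also need another example in Section~\ref{sec:final}. Throughout this section, ``small'' refers to the fixed base.

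We will construct a universe classifying the maps whose fibres have small homotopy sets. We start from a family of Kan complexes over a discrete object, and make it univalent by a bar construction. The idea of completing a family to a univalent one is from \cite{vdBM}.

\subsection{Classifying spaces of equivalences}

Internally, let $\W$ be a simplicially enriched category with set of objects $I$, and let $K$ be an enriched functor from $\W$ to simplicial sets. We also write $\W \to I \times I$ and $K \to I$ for the sums of the $\W(a,b)$ and of the $K_a$. Let $u : \tU \to U$ be the diagonal of the map of bisimplicial sets whose $m$th row is the projection
\[ \sum_{a_0,\ldots,a_m} K_{a_0} \times \prod_{i=1}^m \W(a_{i-1},a_i) \ \longrightarrow\ \sum_{a_0,\ldots,a_m} \prod_{i=1}^m \W(a_{i-1},a_i). \]
Row $0$ gives a square from $K \to I$ to $u$, and identifies $I$ with the vertices of $U$. Row $1$ gives a homotopy $H : \W \times \Delta^1 \to U$ from the source map to the target map. It also gives a homotopy $\widetilde{H} : (K \times_I \W) \times \Delta^1 \to \tU$ over $H$, from $(x,w) \mapsto x$ to $(x,w) \mapsto wx$.

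\begin{lemma} \label{lem:theoremB}
Suppose that every vertex of every $\W(a,b)$ acts by weak equivalences on $K$ and on each $\W(c,-)$. Then the induced maps to the homotopy pullbacks,
\[ K \to I \times^h_U \tU \qquad \text{and} \qquad \W \to I \times^h_U I, \]
are weak equivalences.
\end{lemma}

\begin{proof}
In $\Set$, the first assertion is the enriched form of the lemma underlying Quillen's Theorem~B; see \cite{Moe} and \cite[IV.5]{GJ}. For the second, apply the first to $\W(a,-)$, whose bar construction is contractible. It follows that transporting $\mathrm{id}_a$ gives an equivalence from the space of paths between $a$ and $b$ in $U$ to $\W(a,b)$. By $\widetilde{H}$, this is left inverse up to homotopy to the map induced by $H$.

Form the homotopy pullbacks by pulling back $(\Ex U)^{\Delta^1}$. Then the hypotheses and conclusions are effective sequences, as in Lemma~\ref{lem:classical}, and Proposition~\ref{prop:transfer} applies.
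\end{proof}

We apply this to the following data. Let $I \in \E$ be the set of pairs consisting of a sequence $v : \N \to V$ and the structure of a cellular Kan complex on the sets $\tV_{v(k)}$. Let $K \to I$ be the tautological family. Internally, by countable choice, every Kan complex that is cellular for our base is isomorphic to some $K_a$. Let $\W(a,b) \subseteq K_b^{K_a}$ be the union of the components consisting of weak equivalences.

The hypothesis of Lemma~\ref{lem:theoremB} holds. Indeed, $(-)^{K_c}$ preserves trivial fibrations by Lemma~\ref{lem:lifting}(1), and hence preserves weak equivalences between Kan complexes, by the mapping path space factorization. Moreover, under composition with a weak equivalence $K_a \to K_b$, the preimage of $\W(c,b)$ is $\W(c,a)$.

\begin{proposition} \label{prop:univalent}
The resulting map $u : \tU \to U$ is univalent in $\Sp(\E)$.
\end{proposition}

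\begin{proof}
We must show that $U \to \Eq(u)$ is an equivalence over $U \times U$, and may pull back along the cover $I \times I \to U \times U$. By Lemma~\ref{lem:theoremB}, $u$ pulls back to $K \to I$. So the map becomes
\[ I \times_U I \to \Eq(K \to I). \]

By Lemma~\ref{lem:pi}, the family $K_b^{K_a}$ is the exponential in $\Sp(\E)/(I \times I)$. Its subobjects are unions of components, so are determined by which maps from free objects $Z$ factor through them. Such a map factors through $\Eq(K \to I)$ exactly when the corresponding map of families over $Z$ is a weak equivalence. By Lemma~\ref{lem:classical}(4), this happens exactly when it factors through $\W$. Thus the action of $\W$ on $K$ gives an equivalence $\W \to \Eq(K \to I)$.

The homotopy $\widetilde{H}$ shows that transport in $u$ along $H$ is this action. So the composite
\[ \W \to I \times_U I \to \Eq(K \to I) \]
is an equivalence. The first map is an equivalence by Lemma~\ref{lem:theoremB}, and hence so is the second.
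\end{proof}

\subsection{The classified maps}

\begin{lemma} \label{lem:skolem}
Internally, a Kan complex $X$ with small homotopy sets receives a weak equivalence from some $K_a$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:small}(3), some small simplicial subset of $X$ meets every component. By the same lemma, any small simplicial subset $X'$ is contained in a small one that contains:
\begin{enumerate}
\item a filler for each horn in $X'$;
\item a filler for each map $\partial\Delta^k \to X'$ that has a filler in $X$;
\item a representative of each element of $\pi_k(X,x)$, for all $k \ge 1$ and all vertices $x$ of $X'$.
\end{enumerate}
Iterate this by dependent choice, and let $X''$ be the union. It is small, and Kan by (1). The inclusion $X'' \to X$ is injective on homotopy sets by (2), and surjective by (3) and the choice of the first stage. Finally, apply Lemma~\ref{lem:lifting}(3) to $\emptyset \to X''$.
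\end{proof}

\begin{proposition} \label{prop:classified} \leavevmode
\begin{enumerate}
\item A map is classified by $u$ if its pullback along some cover is.
\item Over a free object $Z$, every classified map is equivalent to $a^*K$ for some $a : Z \to I$, and $a^*K$ is cellular.
\item A fibration $Y \to X$ of Kan objects is classified if and only if, internally, its fibre over every vertex has small homotopy sets.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) follows from Fact~\ref{fact:univalent} and Proposition~\ref{prop:sets}(3).

(2) Since $Z$ is cofibrant, a classifying map is represented by a map $Z \to \Ex U$, that is, by a map to the object $I$ of vertices. The pullback $a^*K$ is cellular by (B2) and Lemma~\ref{lem:cellular}.

(3) Suppose the homotopy sets are small. Let $X' \in \E$ be the set of triples $(x,a,w)$, where $x$ is a vertex and $w : K_a \to Y_x$ is a weak equivalence. By Lemma~\ref{lem:skolem}, $X' \to X$ is a cover. Over $X'$ the fibration is equivalent to a pullback of $K$, so (1) applies.

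Conversely, pull back to a free cover $Z$ of the vertices of $X$. The equivalence given by (2) is represented by a map from $a^*K$ over $Z$, since $a^*K$ is cofibrant. It is a weak equivalence on fibres, and each $K_a$ has small homotopy sets.
\end{proof}

\begin{proposition} \label{prop:universe}
The map $u$ is a universe. It classifies $\N \to 1$ and all monomorphisms.
\end{proposition}

\begin{proof}
We use Proposition~\ref{prop:classified} throughout. Monomorphisms and $\N \to 1$ are classified by (3).

For composition, we must show internally that if $Y \to X$ is a fibration, and $X$ and all the fibres have small homotopy sets, then so does $Y$. By the long exact sequence, each inhabited fibre of $\pi_k Y \to \pi_k X$ is in bijection with a quotient of $\pi_k$ of a fibre of $Y \to X$. So $\pi_k Y$ is small by Lemma~\ref{lem:small}(2).

The remaining operations commute with pullback, so by (1) we may work over a free object $Z$. The factorization of Lemma~\ref{lem:classical}(2) is computed fibrewise over $Z$ and preserves smallness. In particular, any family of small simplicial sets over $Z$ is classified. By (2), the classified objects over $Z$ can be taken to be families of the form $a^*K$, and the maps between them to be maps of $\sE/Z$.

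The diagonal of $a^*K$ is now represented by its path fibration, which has small fibres. The initial object is empty, and a pushout is represented by a double mapping cylinder, which is again a family of small simplicial sets.

For dependent products, let $p : a^*K \to Z$ be the projection and let $Y \to a^*K$ be classified. By closure under composition, $Y \to Z$ is classified. So we can represent $Y \to a^*K$ by a fibration between families of small simplicial sets. By Lemma~\ref{lem:pi} the dependent product is $\Pi_p Y$. Its $k$-simplices over $z$ form a subset of $\Hom(K_{a(z)} \times \Delta^k, Y_z)$, which is small.
\end{proof}

\begin{theorem} \label{thm:admissible}
For every admissible topos $\E$, the $\infty$-category $\Sp(\E)$ is an elementary $\infty$-topos with a natural numbers object, and its $0$-truncated objects form $\E$. Moreover, the following principles hold in all its slices:
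\begin{enumerate}
\item \defemph{sets cover}: every type merely admits a surjection from a set;
\item \defemph{countable choice}: $\prod_{n : \N} \| Y_n \| \to \| \prod_{n : \N} Y_n \|$, for arbitrary types $Y_n$;
\item \defemph{Whitehead's principle}: a type that is $n$-connected for all $n : \N$ is contractible.
\end{enumerate}
\end{theorem}

\begin{proof}
Every object of $\sE$ is small at some level, so every map is classified by the universe of some level. The first sentence therefore follows from Corollary~\ref{cor:lcc} and Propositions~\ref{prop:sets} and~\ref{prop:universe}.

The three principles are propositions, so can be checked over a cover of the base, which we take to be discrete. By the description of subobjects, a family of Kan complexes is merely inhabited exactly where it internally has a vertex. For (1), take the set of vertices. For (2), the product is computed in $\sE$ by Lemma~\ref{lem:pi}, and has a vertex by (B1).

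For (3), the decomposition $\partial\Delta^{n+1} = \Lambda^{n+1}_0 \cup_{\partial\Delta^n} \Delta^n$ shows that the family $(\partial\Delta^n)_{n : \N}$ satisfies the recursion defining the spheres $S^{n-1}$. Every map from a sphere to an $\infty$-connected $Y$ is merely constant. So internally, for all $n$, the fibration $Y^{\Delta^n} \to Y^{\partial\Delta^n}$ is surjective on components, and hence on vertices. Thus $Y \to 1$ is a trivial fibration.
\end{proof}

\section{Sheaves} \label{sec:sheaves}

To reach toposes without enough projectives, we now pass to subtoposes. Fix a Lawvere--Tierney topology $j$ on $\E$. In this section we assume in addition that \emph{the free sets of each level are closed under exponentials}. The maps between two cellular simplicial sets then form a free set, since they are cut out by equations from an exponential of free sets.

\subsection{Local maps}

\begin{definition}
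A map $Y \to B$ in $\Sp(\E)$ is \defemph{local} if $Y_b \to Y_b^{\,p}$ is an equivalence for all $b : B$ and all $j$-dense $p : \Omega$. An object is local if its map to $1$ is. Write $\Sp_j(\E)$ for the full subcategory of local objects.
\end{definition}

As for any nullity condition, local maps are closed under pullback, composition, diagonals, and dependent product along arbitrary maps \cite{RSS}. It follows that a map with local codomain is local if and only if its domain is. The reflection onto local maps is obtained in \cite{RSS} from a recursive higher inductive type, so here it has to be constructed.

Let $Z$ be a free cover of the set of dense truth values, and write $p_z$ for the value of $z$. Choose a trivial fibration $D \to \{ z \in Z \mid p_z \}$ with $D$ cellular. We take both at the lowest level. Then $D \to Z$ is a family of cellular Kan complexes $D_z$ representing the propositions $p_z$. The cone $C_z = D_z \star \Delta^0$ is cellular and simplicially contractible. Let $J$ be the internal family consisting of the horn inclusions and the inclusions
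\[ (D_z \times \Delta^k) \cup (C_z \times \partial\Delta^k) \ \longrightarrow\ C_z \times \Delta^k. \]
Write its members as $M_i \to N_i$. They are degreewise decidable cell inclusions between cellular simplicial sets, with connected codomains, and their index set is free.

\begin{lemma} \label{lem:local}
A map $Y \to B$ with $B$ Kan is a fibration and local if and only if, internally, all lifting problems of members of $J$ against it have solutions.
\end{lemma}

\begin{proof}
We may assume that it is a fibration. By Lemmas~\ref{lem:classical}(3) and~\ref{lem:lifting}(2), the map
\[ Y^{C_z} \to Y^{D_z} \times_{B^{D_z}} B^{C_z} \]
is a fibration between fibrations over $B^{C_z}$. The lifting condition says that it is trivial. Since $C_z$ is simplicially contractible, the constant maps meet every component of $B^{C_z}$. Over the constant map at $b$, the map is $Y_b^{C_z} \to Y_b^{D_z}$, and $Y_b \to Y_b^{C_z}$ is a homotopy equivalence. So by Lemma~\ref{lem:classical}(4), the condition holds exactly when all the maps $Y_b \to Y_b^{D_z}$ are weak equivalences. By Lemma~\ref{lem:pi}, this is locality.
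\end{proof}

\begin{proposition} \label{prop:reflection}
For every $B$, the local maps are reflective in $\Sp(\E)/B$. The reflections commute with pullback, and preserve the property of being classified by the universe of any given level.
\end{proposition}

\begin{proof}
Let $X \to B$ be a map of cellular objects with $B$ Kan. Call a factorization $X \to Y \to B$ \emph{solved} if it is equipped with a function choosing a solution to each lifting problem of $J$ against $Y \to B$. Morphisms of solved factorizations preserve the choices.

\emph{There is an initial solved factorization.} We use the method of \cite{CHM,Swa}. Internally, consider well-founded trees of the following two forms:
\begin{itemize}
\item a simplex $x$ of $X$;
\item a tuple $(i,b,c,a)$, where $b : N_i \to B$ is a simplicial map, $c$ is a simplex of $N_i$ outside $M_i$, and $a$ assigns a tree to each simplex of $M_i$.
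\end{itemize}
Such W-types exist in any topos with a natural numbers object \cite{MP}. A tree has a dimension and an image in $B$, namely those of $x$ or of $c$. A simplicial operator $\theta$ acts on $x$ as in $X$. It sends $(i,b,c,a)$ to $a(\theta^*c)$ if $\theta^*c \in M_i$, and to $(i,b,\theta^*c,a)$ otherwise. Call a tree \emph{good} if at each of its nodes $a$ preserves dimensions, commutes with operators, and lies over $b$.

The good trees form a simplicial set $LX$ over $B$. It is solved: a problem $(i,a,b)$ has the solution that extends $a$ by $c \mapsto (i,b,c,a)$. A morphism $h$ to another solved factorization must send $(i,b,c,a)$ to the value at $c$ of the chosen solution of $(i,ha,b)$. This defines $h$ by recursion, and a simultaneous induction shows that it commutes with operators. So $LX$ is initial. By Lemma~\ref{lem:local}, $LX \to B$ is a fibration and is local.

\emph{The map $X \to LX$ is a cofibration.} Factor it as a cell inclusion $X \to Q$ followed by a trivial fibration $Q \to LX$. For each lifting problem of $J$ against $Q \to B$, the chosen solution of its image in $LX$ lifts to a solution in $Q$, by Lemma~\ref{lem:lifting}(1). Since $Q$ and $B$ are cellular, these problems form a free object, and so we can choose such lifts. This makes $Q \to LX$ a morphism of solved factorizations. By initiality it has a section under $X$, so $X \to LX$ is a retract of $X \to Q$.

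\emph{The map $X \to LX$ is left orthogonal to local maps.} Represent a local map by a fibration $q : Y \to Y'$ between cellular Kan objects. The lifting problems of $J$ against $q$ form a free object, so by Lemma~\ref{lem:local} we can choose solutions for all of them. Given a square from $X \to LX$ to $q$, the object $LX \times_{Y'} Y$ becomes a solved factorization: solve first in $LX$, and then along $q$. Its projection to $LX$ is a morphism, and so has a section under $X$. This fills the square. By Fact~\ref{fact:model}, every square in $\Sp(\E)$ from $X \to LX$ to a local map therefore has a filler. Since the iterated diagonals of a local map are local, the space of fillers is contractible. Hence $LX \to B$ is the reflection of $X \to B$.

The reflections commute with pullback because dependent products preserve local maps. For the last assertion we may therefore assume, by Proposition~\ref{prop:classified}, that $B$ is free and $X$ is a family of small simplicial sets. Each $b : N_i \to B$ is then constant. So the fibre of $LX$ over a point consists of trees with labels and branchings drawn from small sets. Such a tree is determined by a set of finite sequences from a small set. Since $\Omega$ is small, so is the fibre.
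\end{proof}

\subsection{The \texorpdfstring{$\infty$}{infinity}-topos of local objects}

\begin{theorem} \label{thm:sheaves}
$\Sp_j(\E)$ is an elementary $\infty$-topos with a natural numbers object. Its $0$-truncated objects form the topos of $j$-sheaves in $\E$.
\end{theorem}

\begin{proof}
Finite limits and dependent products are inherited from $\Sp(\E)$. Finite colimits and the natural numbers object are the reflections of those of $\Sp(\E)$. For an object of $\E$, locality is the internal form of the sheaf condition, which identifies the $0$-truncated objects. A proposition is local if and only if it is $j$-closed, so the sheaf $\Omega_j$ of closed truth values classifies subobjects in $\Sp_j(\E)$.

Let $u : \tU \to U$ be the universe of some level, and let $u_j$ be its restriction to the subobject $U_j \subseteq U$ where the fibre is local. It is univalent, and classifies exactly the local maps classified by $u$.

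As in \cite[\S 3]{RSS}, the object $U_j$ is itself local. Indeed, for dense $p$, the map $U_j \to U_j^{\,p}$ has the inverse $Y \mapsto \prod_{x : p} Y(x)$. This lands in $U_j$ because $u$ is a universe classifying $p$. One composite is the identity by locality and univalence. The other is the identity because, given $x : p$, the type $p$ is contractible.

Thus $u_j$ is a univalent map of $\Sp_j(\E)$. Its classified maps are closed under composition, diagonals and dependent products, as these are computed in $\Sp(\E)$. They are closed under finite colimits in slices by Proposition~\ref{prop:reflection}. Every map of $\Sp_j(\E)$ is local, and so is classified by $u_j$ at some level.
\end{proof}

\section{The \texorpdfstring{$\infty$}{infinity}-topos of a tripos} \label{sec:final}

It remains to apply the general theory. We first construct the impredicative universe, then reduce arbitrary triposes to realizability, and finally collect the results.

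\subsection{The impredicative universe}

Let $A$ be an ordinary partial combinatory algebra with more than one element, and let $\E = \RT(A)$. Call a set or type $Y$ \defemph{null} if $Y \to Y^{\nabla 2}$ is an equivalence. Null sets are the discrete objects of \cite{HRR}, and the next lemma is a form of their characterization.

Let $V$ be $\nabla$ of the power set of $A$, and let $\tV = \{ (S,a) \mid a \in S \subseteq A \}$, with $(S,a)$ labelled by $a$.

\begin{lemma} \label{lem:modest}
The map $\tV \to V$ is a base, and its small sets are exactly the null sets.
\end{lemma}

\begin{proof}
As in Proposition~\ref{prop:rt-admissible}, the families of free sets over $Z \in \PA$ are, up to isomorphism, the maps $X \to Z$ in $\PA$ whose labelling is injective on each fibre. So (B1) holds. Diagonals are of this form, and so are $0$, $1$, $2$ and $\N$, since distinct numerals are distinct in $A$. A composite of such maps is of this form after pairing each label with that of its image in the middle object. This gives (B2).

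Let $X \to Z$ be such a map. For $Z' \in \PA$, a morphism $Z' \times \nabla 2 \to X$ over $Z$ sends $(z,0)$ and $(z,1)$ to elements of one fibre with the same label. These are equal, so free sets are null. Since $\nabla 2$ is inhabited and internally projective, quotients of null sets are null.

Conversely, let $Y \to Z$ be a family of null sets, and cover $Y$ by $G \in \PA$. Choose one element of $G$ for each pair of a point of $Z$ and a label that occurs. This gives $G' \subseteq G$ and a retraction $r$. The function $G \times \nabla 2 \to G$ sending $(g,0)$ to $g$ and $(g,1)$ to $rg$ is a morphism over $Z$. Since $Y$ is null, the cover $G \to Y$ is equal to its composite with $r$. So $G'$ covers $Y$, and it is a family of free sets.

Finally, (B3) holds because null sets are closed under subsets and exponentials.
\end{proof}

\begin{proposition} \label{prop:impredicative}
In $\Sp(\RT(A))$, the maps with null fibres are exactly those classified by a single universe. They include $\N \to 1$ and all monomorphisms, and are closed under dependent product along every map.
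\end{proposition}

\begin{proof}
The free sets of Lemma~\ref{lem:modest} are free at every level, so Section~\ref{sec:universes} gives a universe. It classifies the fibrations whose fibres have null homotopy sets.

Let $Y$ be a fibre of a fibration. By Lemma~\ref{lem:pi}, $Y^{\nabla 2}$ is computed degreewise. Since $\nabla 2$ is internally projective, $\pi_0(Y^{\nabla 2}) = (\pi_0 Y)^{\nabla 2}$ and $\pi_k(Y^{\nabla 2},y) = \pi_k(Y,y)^{\nabla 2}$. So $Y$ is null if and only if its homotopy sets are. This proves the first assertion.

The maps $\N \to 1$ and the monomorphisms are classified by Proposition~\ref{prop:universe}. Any product of null types is null, since products commute with $(-)^{\nabla 2}$.
\end{proof}

\subsection{From triposes to realizability}

The following reduction combines a theorem of Miquel with the familiar comparison between a tripos and its completion under existential quantification; compare \cite{Hof,MT}.

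\begin{proposition} \label{prop:tripos}
For every tripos $\trip$ there is an algebra $(A,\Phi)$ such that $\Set[\trip]$ is a sheaf subtopos of $\RT(A,\Phi)$, and the free sets of each level of $\RT(A,\Phi)$ are closed under exponentials.
\end{proposition}

\begin{proof}
By \cite{Miq2}, $\trip$ is isomorphic to the tripos of an implicative algebra. By \cite{Miq1}, such an algebra is a complete lattice $A$ with an implication, a total application satisfying $ab \le c \Leftrightarrow a \le (b \to c)$, and a separator $\Phi$; and these make $(A,\Phi)$ an algebra in our sense. The predicates of the tripos on $X$ are the functions $X \to A$, with $\varphi \vdash \psi$ when $\bigwedge_x (\varphi(x) \to \psi(x)) \in \Phi$. Equivalently, some $e \in \Phi$ has $e\,\varphi(x) \le \psi(x)$ for all $x$.

Thus a partitioned assembly is a set with a $\trip$-predicate. So $\PA$ is locally cartesian closed: the exponential of $X$ and $Y$ over $Z$ is the set of all pairs $(z, f : X_z \to Y_z)$, with the predicate
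\[ \ell(z) \wedge \forall x \in X_z\, (\ell(x) \to \ell(fx)). \]
This is also the exponential in $\RT(A,\Phi)$, since the comparison map induces a bijection on maps out of each partitioned assembly. Its fibres have size less than $\kappa$ if those of $X$ and $Y$ do. This proves the second assertion.

Taking principal downsets embeds $\trip$ into the realizability tripos, reflecting the order. For $\alpha : X \to DA$, let $X_\alpha = \{ (x,a) \mid a \in \alpha(x) \}$. Let $\lambda(\alpha) \in \trip(X)$ be the existential quantification of the predicate $(x,a) \mapsto a$ along $X_\alpha \to X$. Unwinding the definitions, $\lambda(\alpha) \vdash \psi$ if and only if $\alpha \vdash {\downarrow}\psi$. So $\lambda$ is left adjoint to the embedding. It commutes with substitution by the Beck--Chevalley condition, and it preserves the top element since $\lambda({\downarrow}\psi) \cong \psi$.

It also preserves binary meets. Indeed, $\alpha \wedge \beta \vdash {\downarrow}\psi$ if and only if $a \wedge b \vdash \psi(x)$ over $X_\alpha \times_X X_\beta$. By the Frobenius and Beck--Chevalley conditions, this holds if and only if $\lambda(\alpha) \wedge \lambda(\beta) \vdash \psi$. We therefore have a geometric inclusion of triposes, and it induces one of toposes \cite[\S 2.5]{vO}.
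\end{proof}

\subsection{The main theorem}

\begin{theorem} \label{thm:main} \leavevmode
\begin{enumerate}
\item For every tripos $\trip$ on $\Set$, there is an elementary $\infty$-topos with a natural numbers object whose category of $0$-truncated objects is equivalent to $\Set[\trip]$.
\item For a realizability topos $\RT(A,\Phi)$ one can take $\Sp(\RT(A,\Phi))$. In this $\infty$-topos sets cover, and countable choice and Whitehead's principle hold.
\item For a nontrivial partial combinatory algebra $A$, the $\infty$-topos $\Sp(\RT(A))$ has a universe that contains $\N$ and all propositions and is closed under dependent products along arbitrary maps.
\end{enumerate}
In particular, all of this applies to the effective topos.
\end{theorem}

\begin{proof}
Part (1) follows from Propositions~\ref{prop:rt-admissible} and~\ref{prop:tripos} and Theorem~\ref{thm:sheaves}. Part (2) follows from Proposition~\ref{prop:rt-admissible} and Theorem~\ref{thm:admissible}. Part (3) is Proposition~\ref{prop:impredicative}.
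\end{proof}

Let $\mathsf{HoTT}$ denote the type theory of Theorem~\ref{thm:language}, extended by propositional resizing and by an empty type, natural numbers and pushouts in every universe. These types are specified by their universal properties, so their computation rules are propositional. Higher-order arithmetic is read in $\mathsf{HoTT}$ in the usual way, with truncated $\exists$ and $\vee$. The following corollaries use the cardinal hypothesis of Theorem~\ref{thm:language}.

\begin{corollary} \label{cor:models}
For every tripos $\trip$ on $\Set$, there is a contextual category modelling $\mathsf{HoTT}$ in which a sentence of higher-order arithmetic holds if and only if it holds in $\Set[\trip]$.
\end{corollary}

\begin{proof}
In the $\infty$-topos of Theorem~\ref{thm:main}, the universes of the levels classify increasing classes of maps. Each contains the monomorphisms, the subobject classifier and the natural numbers. Choose a sequence $u_n$ of them such that $u_{n+1}$ classifies $U_n \to 1$.

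Let $\mathcal{C}$ be the full subcategory of objects classified by some $u_n$. It is essentially small, and is closed under finite limits, finite colimits and dependent products. It satisfies the hypotheses of Theorem~\ref{thm:language}, which gives the contextual category. The universal properties of colimits and of the natural numbers are stable under pullback, so they hold in the type theory. The subobject classifier gives resizing.

Finally, the $0$-truncated objects of $\mathcal{C}$ form a full subcategory of $\Set[\trip]$ that contains $\N$ and $\Omega$ and is closed under finite limits and exponentials. So the two have the same higher-order arithmetic.
\end{proof}

\begin{corollary} \leavevmode
\begin{enumerate}
\item $\mathsf{HoTT}$ is consistent with all of the following at once: Church's thesis, Markov's principle, countable choice, sets cover, Whitehead's principle, and a univalent universe which, up to equivalence, contains $\N$ and all propositions and is closed under $\Sigma$-types, identity types, pushouts and products over arbitrary types.
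\item $\mathsf{HoTT}$ is consistent with the existence of a surjection from $\N$ onto the Dedekind reals.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply the preceding proof to $\Sp(\Eff)$, choosing $u_0$ large enough that $\mathcal{C}$ contains the universe of Proposition~\ref{prop:impredicative}. Church's thesis and Markov's principle hold in $\Eff$ \cite{Hyl}. For (2), apply Corollary~\ref{cor:models} to the tripos of Bauer and Hanson \cite{BH}, in whose topos there is such a surjection.
\end{proof}

\end{document}
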